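\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bt}{\mathbf t}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\mov}{\mathrm{mov}}
\newcommand{\tev}{(\widetilde{ev}_\star)_*}
\newcommand{\dl}{\langle\!\langle}
\newcommand{\dr}{\rangle\!\rangle}

\begin{document}
\title{Quantum Lefschetz theorem for semi-positive vector bundles}
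\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth Deligne--Mumford stack with projective coarse moduli, and let $Y$ be the zero locus of a transverse section of a vector bundle $E$ which is nonnegative on rational orbifold curves. We construct from the local Gromov--Witten theory of $E^\vee$ an explicit series that lies on the Lagrangian cone of $Y$. This extends J.~Wang's quantum Lefschetz theorem without convexity from sums of line bundles to vector bundles. We deduce it from a comparison formula that holds in every genus. For ample $E$, the same formula gives a closed quantum Lefschetz theorem in genus one. Examples show that positivity cannot be omitted and that no such Euler class formula exists in genus two or more.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{quantum Lefschetz theorem} computes Gromov--Witten (GW) invariants of the zero locus $Y$ of a section of a vector bundle $E$ in terms of the ambient space $X$. The earlier results closest to ours fall into three groups.
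\begin{enumerate}
\item In genus zero, if $E$ is \emph{convex}, the virtual class of $Y$ is an Euler class on the moduli of stable maps to $X$ \cite{KKP}. This leads to statements about Givental's Lagrangian cone $\mathcal L_Y$ \cite{CG,Ts,Co,CCIT}. On an orbifold, even an ample line bundle need not be convex, and the Euler class formula can then fail \cite{CGIJJM}.
\item Without convexity, GIT quotients can be treated by quasimap wall-crossing \cite{W1,Zh,HS,JSZ}. For a general stack $X$, J.~Wang \cite{W2} proved a genus zero theorem when $E$ is a \emph{direct sum of semi-positive line bundles}: the hypergeometric modification of an admissible series on $\mathcal L_X$ restricts to a point of $\mathcal L_Y$. Both his statement and his proof use the splitting of $E$.
\item In genus one, complete intersections in projective space have been treated by reduced invariants \cite{LZ,Zi} and by quasimaps \cite{KL,GZZ}. In any genus, Fan--Lee \cite{FL} give a recursive algorithm, subject to a degree bound, for hypersurfaces in smooth projective varieties. The logarithmic gauged linear sigma model \cite{CJR} is another general approach.
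\end{enumerate}
We extend Wang's theorem in two directions. The bundle $E$ need not split, and the theorem becomes the genus zero case of a formula valid in all genera. The genus one case is again an Euler class formula on the ordinary moduli of stable maps to $X$. To our knowledge that formula is new even for hypersurfaces in varieties.

\subsection{Main theorem}
Let $X$ be a smooth Deligne--Mumford stack over $\C$ with projective coarse moduli. Let $s$ be a section of a vector bundle $E$, transverse to the zero section, with zero locus $Y$. Write $i:\bar IY\to\bar IX$ for the inclusion of rigidified inertia stacks.

We call $E$ \emph{semi-positive} if, for every morphism $f:C\to X$ from a smooth twisted curve of genus zero, there is no nonzero map from $f^*E$ to a line bundle of negative degree. Every nef bundle is semi-positive, and so are the bundles in \cite{W2}. The property passes to pullbacks, direct sums and quotients.

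On the inertia stack we have $E=\bigoplus_{0\le a<1}E_a$, where the tautological automorphism acts on $E_a$ by $\exp(2\pi\sqrt{-1}a)$. Put $e_\kappa(V)=\sum_j\kappa^{\operatorname{rk}V-j}c_j(V)$, and define the \emph{age factor}
\[
\Upsilon(\kappa,z)=\prod_{0<a<1}e_{\kappa+(1-a)z}(E_a)\in H^*(\bar IX)[\kappa,z].
\]
An \emph{input} is an even series $\bt(z)\in H^*(\bar IX)[z][\![t_1,\dots,t_N]\!][\![\mathrm{Eff}(X)]\!]$ which vanishes when the Novikov variables $q$ and the $t_j$ are zero. On a moduli stack $\K_{g,m+n}(X,\beta)$ of twisted stable maps, we call the first $m$ markings \emph{heavy} and the last $n$ \emph{light}. We put
\[
\bt^{\boxtimes n}=\prod_{j\ \mathrm{light}}ev_j^*\bt(-\psi_j).
\]
Let $\pi$ be the universal curve, $f$ the universal map, $\omega$ the relative dualizing sheaf, and $\Sigma_j$ the $j$th marked gerbe.

On $\K_{0,1+n}(X,\beta)$ we denote the heavy marking by $\star$. By semi-positivity (Lemma \ref{lem:van}),
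\[
\cV=\pi_*\big(f^*E\otimes\omega(\Sigma_\star)\big)=\big(R^1\pi_*f^*E^\vee(-\Sigma_\star)\big)^\vee
\]
is a vector bundle, whether or not $E$ is convex. Our replacement for the hypergeometric modification is
\begin{equation}\label{eq:I}
I(\bt;\kappa,z)=\Upsilon(\kappa,z)\bigg(z+\bt(z)+\sum_{\beta,n}\frac{q^\beta}{n!}\tev\Big(\frac{e_{\kappa+z}(\cV)\,\bt^{\boxtimes n}}{z-\psi_\star}\cap[\K_{0,1+n}(X,\beta)]^\vir\Big)\bigg).
\end{equation}
Up to signs, the bracket is the equivariant $J$-function of the total space of $E^\vee$, with equivariant parameter $\kappa+z$. Let
\[
\mu(\bt;\kappa,z)=[I(\bt;\kappa,z)-z]_+
\]
be the truncation to nonnegative powers of $z$.

For $\gamma=\prod_{j\le m}ev_j^*(\gamma_j)\psi_j^{a_j}$ with $\gamma_j\in H^*(\bar IY)$, and an input $\tau$ on $Y$, write
\[
\dl\gamma\dr^Y_{g,m}(\tau)=\sum_{\beta,n}\frac{q^\beta}{n!}\int_{[\K_{g,m+n}(Y,\beta)]^\vir}\gamma\,\tau^{\boxtimes n}.
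\]

\begin{theorem}\label{thm:main}
Let $E$ be semi-positive, let $\bt$ be any input, and put $\tau=i^*\mu(\bt;0,z)$.
\begin{enumerate}
\item We have $J^Y(\tau,z)=i^*I(\bt;0,z)$. In particular, $i^*I(\bt;0,-z)$ lies on $\mathcal L_Y$.
\item For all $\gamma_1\in H^*(\bar IX)$, $\gamma_2\in H^*(\bar IY)$ and $a,b\geq0$,
\begin{multline*}
\dl ev_1^*(i^*\gamma_1)\psi_1^a\,ev_2^*(\gamma_2)\psi_2^b\dr^Y_{0,2}(\tau)\\
=\sum_{\beta,n}\frac{q^\beta}{n!}\int_{[\K_{0,2+n}(X,\beta)]^\vir}ev_1^*(\gamma_1)\psi_1^a\,ev_2^*(i_*\gamma_2)\psi_2^b\;\bt^{\boxtimes n}\,e\big(\pi_*(f^*E\otimes\omega(\Sigma_1))\big).
\end{multline*}
\item Take $\bt$ independent of $q$. Let $\beta$ be a degree such that $H^0(C,f^*E^\vee)=0$ for all genus one twisted stable maps $f:C\to X$ of degree $\beta$. Then
\[
\operatorname{Coeff}_{q^\beta}\dl1\dr^Y_{1,0}(\tau)=\sum_n\frac1{n!}\int_{[\K_{1,n}(X,\beta)]^\vir}\bt^{\boxtimes n}\,e\big(\pi_*(f^*E\otimes\omega)\otimes\mathbb H^\vee\big),
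\]
where $\mathbb H=\pi_*\omega$ is the Hodge line bundle. The hypothesis holds for every $\beta\ne0$ if $E$ is ample.
\end{enumerate}
\end{theorem}

Part (1) contains the main theorem of \cite{W2}, as explained in \S\ref{sec:twintro}. Part (2) extends the two-pointed quantum Serre duality of Heath--Shoemaker \cite{HS} beyond GIT quotients.

If the isotropy groups act trivially on $E$, for instance if $X$ is a variety, then $\Upsilon=1$ and $\bt\mapsto\mu$ is an invertible formal change of variables. For ample $E$, part (3) then gives \emph{all} genus one descendant invariants of $Y$ of nonzero degree with ambient insertions, in terms of integrals over stable maps to $X$ and the degree zero invariants of $Y$. If $\Upsilon\neq1$, not every ambient input $\tau$ occurs. This is also the case in \cite{W2}.

All three parts come from one identity. A \emph{tail} of a curve is a connected genus zero subcurve which has no heavy marking and meets the rest of the curve in one node. The \emph{core} is the union of the components that lie in no tail. Let
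\[
\cN_{g,m|n}(\beta)\subset\K_{g,m+n}(X,\beta)
\]
be the locus of maps that send the core into $Y$. We give it a stack structure and a virtual class in \S\ref{sec:aux}.

\begin{theorem}\label{thm:allg}
With $E,\bt,\tau$ as above, let $(g,m)\ne(0,0)$, and let $\gamma$ be a product of descendants of arbitrary classes in $H^*(\bar IY)$ at the heavy markings. Then
\[
\dl\gamma\dr^Y_{g,m}(\tau)=\sum_{\beta,n}\frac{q^\beta}{n!}\int_{[\cN_{g,m|n}(\beta)]^\vir}\gamma\,\bt^{\boxtimes n}.
\]
\end{theorem}

One would like Euler class formulas as in Theorem \ref{thm:main} for all bundles and all genera. We show in \S\ref{sec:ex} that they do not exist. Semi-positivity cannot be dropped in genus zero, and the extra hypothesis in (3) cannot be dropped. In each genus $g\ge2$ there is a counterexample with $E$ an ample line bundle.

\subsection{Relation to twisted Gromov--Witten invariants}\label{sec:twintro}
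Let $\mathcal L_X^{tw}$ be the cone of the $(e_\kappa,E)$-twisted theory \cite{CG,Ts}. A conjecture of Coates--Corti--Iritani--Tseng \cite[Conjecture 5.2]{OP}, in the general form stated in \cite{W2}, predicts the following: if the restriction to $Y$ of a point of $\mathcal L_X^{tw}$ has a limit at $\kappa=0$, then this limit lies on $\mathcal L_Y$. Sultani--Webb \cite{SW} disproved the conjecture and proved a corrected version for quasimap $I$-functions. We obtain a version for all semi-positive bundles.

\begin{corollary}\label{cor:ccit}
Let $E$ be semi-positive, and let $F(\kappa,-z)$ be a point of $\mathcal L_X^{tw}$. Suppose that $F=\Upsilon G$, where the coefficients of $G$ lie in $H^*(\bar IX)[\kappa,z,z^{-1}]$. Then $F(0,z)=I(\bt;0,z)$ for some input $\bt$. Hence $i^*F(0,-z)$ lies on $\mathcal L_Y$.
\end{corollary}

Wang's hypergeometric modifications satisfy this hypothesis (Lemma \ref{lem:wang}). So his theorem follows, and Theorem \ref{thm:allg} extends it to all genera. Divisibility by $\Upsilon$ cannot be omitted (Example \ref{ex:div}).

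\subsection{Sketch of the main idea of the proof}
The universal curve carries an effective divisor $Z$, supported on the tails and the light orbifold markings, such that $\omega(-Z)$ is trivial on the tails. Regarded as a section of $f^*E(Z)$, the section $f^*s$ cuts out $\cN$. For $(g,m)=(0,1)$, $(0,2)$ and $(1,0)$, the core has a distinguished differential without zeros. Then $\cO(Z)$ is essentially $\omega$, and Serre duality shows that $R\pi_*f^*E(Z)$ is a vector bundle.

Theorem \ref{thm:allg} is proved in two steps. We first prove its analogue for the classes $e_\kappa(R\pi_*f^*E(Z))$ and $e_\kappa(R\pi_*f^*E)$, by adding the tails to $Z$ in order of size. We then pass to the deformation to the normal cone of $Y$. There, torus localization expresses both sides of Theorem \ref{thm:allg} through such twisted classes at $\kappa=0$.

The deformation to the normal cone was used for quantum Lefschetz in \cite{FL,W2}. What allows us to treat non-split bundles is that $E$ extends over it as a universal \emph{quotient} bundle, which is again semi-positive. The shape of Theorem \ref{thm:allg} is modelled on quasimap wall-crossing \cite{CK,Zh}, and the removal of tails in genus one is modelled on \cite{KL,GZZ}. Corrections of Euler classes along tails appear in Bertram \cite{Be}. The passage to $E^\vee$ comes from quantum Serre duality \cite{CG}, and the translation $\kappa\mapsto\kappa+z$ is familiar from shift operators \cite{Ir}.

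\subsection{Outline}
In \S\ref{sec:back} we recall the facts we use and define $Z$. In \S\ref{sec:rec} we prove the relation for twisted invariants. Section \ref{sec:proof} contains the proofs of the theorems and the examples. The appendix proves the Riemann--Roch formula used in \S\ref{sec:rec}.

\subsection{Notation and convention}
Cohomology has complex coefficients and Chow groups have rational coefficients. We identify the cohomology of the inertia stack with that of $\bar IX$, and products on $\bar IX$ are ordinary cup products. The variables $t_j$ may be even or odd. Unstable terms are omitted from all sums. Degrees on $Y$ are recorded by their images in $\mathrm{Eff}(X)\subset H_2(X,\mathbb Q)$. For a perfect complex $V$, the class $e_\kappa(V)$ is an invertible Laurent series in $\kappa^{-1}$. We write $\langle a\rangle$ for the fractional part of $a$, and $[\,\cdot\,]_-$ for the truncation to negative powers of $z$.

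\section{Background on Gromov--Witten theory}\label{sec:back}

\subsection{Orbifold Gromov--Witten theory}
We use the conventions of \cite{AGV}. Let $\mathbb L_j$ be the cotangent line of the coarse curve at the $j$th marking, and $\psi_j=c_1(\mathbb L_j)$. Put $\tev=\mathrm{inv}_*\circ r\,(ev_\star)_*$, where $r$ is the order of the marking and $\mathrm{inv}$ is the involution of $\bar IX$. The $J$-function is
\[
J^Y(\tau,z)=z+\tau(z)+\sum_{\beta,n}\frac{q^\beta}{n!}\tev\Big(\frac{\tau^{\boxtimes n}}{z-\psi_\star}\cap[\K_{0,1+n}(Y,\beta)]^\vir\Big),
\]
and $\mathcal L_Y$ consists of the series $J^Y(\tau,-z)$. The twisted function $J^{tw}$ and the cone $\mathcal L_X^{tw}$ are defined in the same way on $X$, with the extra factor $e_\kappa(R\pi_*f^*E)/ev_\star^*e_\kappa(E_0)$. Their inputs may depend on $\kappa$.

At a marking $\Sigma$ of order $r$, the line bundle $\cO(\Sigma)|_\Sigma$ has age $1/r$ and first Chern class $-\psi/r$. Push-forward from $\Sigma$ takes invariants. Therefore
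\begin{equation}\label{eq:mark}
e_\kappa\big(\pi_*(f^*E(j\Sigma)|_\Sigma)\big)=e_{\kappa-j\psi/r}\big(ev^*E_{\langle-j/r\rangle}\big),\qquad j\in\mathbb Z.
\end{equation}

We use the following standard facts.
\begin{itemize}
\item[(F1)] The stack $\mathfrak M$ of twisted curves is smooth \cite{Ol}. Near a node of order $r$, the universal curve is $[\{uv=\xi\}/\boldsymbol\mu_r]$. The parameters $\xi$ of the nodes are part of a coordinate system, and $\xi^r$ smooths the coarse node. The branch $\{\xi=0\}$ therefore has normal bundle $N$ with $c_1(N)=-(\psi+\psi')/r$, where $\psi,\psi'$ are the cotangent classes at the node.
\item[(F2)] The Gysin pullback of $[\K]^\vir$ to the stack of curves with a distinguished separating node is $\sum\Delta^!([\K']^\vir\times[\K'']^\vir)$ on $\bigsqcup\K'\times_{\bar IX}\K''$. The sum is over splittings of the discrete data, and the fibre product uses $ev$ and $\mathrm{inv}\circ ev$ \cite[\S5]{AGV}.
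\item[(F3)] The stack $\K$ is the truncation of an open substack of a derived mapping stack. This derived stack has tangent complex $R\pi_*f^*T_X$ over $\mathfrak M$, so it is quasi-smooth, and it induces the usual virtual class \cite{STV,HLP}. The derived zero locus of a section of a vector bundle on a quasi-smooth stack $M$ has virtual class $0^![M]^\vir$ \cite{KKP,Ma}.
\item[(F4)] Let $\C^*$ act on a quasi-smooth Deligne--Mumford stack $M$. After inverting the equivariant parameter, push-forward from the fixed locus $M^{\fix}$ is an isomorphism. It sends $[M^{\fix}]^\vir/e(N^\vir)$ to $[M]^\vir$ \cite{GP,AKLPR}.
\end{itemize}

\subsection{The divisor of tails}
Fix $(g,m)\ne(0,0)$. Any two tails of a curve are nested or disjoint. Indeed, otherwise they would cover the curve, which would then have genus zero and no heavy marking. So the core is connected, has genus $g$, and contains the heavy markings.

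Let $T$ be a tail, attached at a node of order $r_T$ with parameter $\xi$. Locally on $\mathfrak M$, it sweeps out a reduced Cartier divisor $\cT$ in the universal curve, lying over $\{\xi=0\}$. With $r_j$ the order of $\Sigma_j$, define the effective Cartier divisor
\[
Z=\sum_{j\ \mathrm{light}}(r_j-1)\Sigma_j+\sum_Tr_T\,\cT .
\]
The second sum runs over all tails, maximal or not. The canonical section $1_Z$ of $\cO(Z)$ vanishes identically on the tails. It is nonzero at the heavy markings and at the generic points of the core.

\begin{lemma}\label{lem:Z}
The line bundle $\omega(-Z)$ is trivial on every tail. Moreover,
\[
\cO(Z)\cong
\begin{cases}
\omega((r+1)\Sigma_\star)\otimes\pi^*\mathbb L_\star&(g,m)=(0,1),\\
\omega(\Sigma_1+\Sigma_2)&(g,m)=(0,2),\\
\omega\otimes\pi^*\mathbb H^\vee&(g,m)=(1,0),
\end{cases}
\]
where $r$ is the order of $\Sigma_\star$.
\end{lemma}

\begin{proof}
Let $\underline C$ be the coarse curve, with markings $x_j$ and tail divisors $\underline\cT$. These divisors pull back to $r_j\Sigma_j$ and $r_T\cT$, and the log dualizing sheaf pulls back to the log dualizing sheaf. Hence $\omega(-Z+\sum_{j\le m}\Sigma_j)$ is the pullback of
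\[
M=\omega_{\underline C}\Big(\sum_{j\le m}x_j-\sum_T\underline\cT\Big).
\]
Consider a component of a tail with $c$ nodes leading away from the core. Both $\omega_{\underline C}$ and $\cO(\sum\underline\cT)$ have degree $c-1$ on it. Thus $M$ is trivial on tails. On the core, $M$ restricts to $\omega_{\mathrm{core}}(\sum_{j\le m}x_j)$.

In the three cases the core is, respectively, a rational curve; a chain joining $x_1$ to $x_2$; and a smooth genus one curve or a cycle of rational curves. So $M(x_\star)$, $M$ and $M$, respectively, are trivial on fibres. As $\mathfrak M$ is reduced, they are pulled back from $\mathfrak M$. In the first two cases, restriction to a heavy marking identifies them with $\mathbb L_\star^\vee$ and $\cO$. In the third case, the map of line bundles $\pi_*M\to\mathbb H$ is nonzero on every fibre.
\end{proof}

\begin{lemma}\label{lem:van}
Let $E$ be semi-positive, and let $f:C\to X$ be a map from a connected twisted curve.
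\begin{enumerate}
\item If $C$ has genus zero, a section of $f^*E^\vee$ which vanishes at one point is zero.
\item A section of $f^*E^\vee\otimes\omega(-Z)$ which vanishes on the core is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
On a component containing a zero $x$, the section is a map $f^*E\to\cO(-x)$, so it vanishes there. It then has a zero on each adjacent component, and (1) follows. Part (2) follows from (1) and Lemma \ref{lem:Z}, applied to the maximal tails.
\end{proof}

\section{A recursive relation about twisted invariants}\label{sec:rec}
The section $s$ plays no role here. We allow $\bt$ to depend polynomially on $\kappa$, and we write $I=I(\bt;\kappa,z)$ and $\mu=\mu(\bt;\kappa,z)$. Fix an ample line bundle on the coarse space of $X$. The \emph{size} $|(\beta,n)|$ is the degree of this bundle on $\beta$, plus $n$. A tail of degree $\beta$ with $n$ light markings has size $|(\beta,n)|$.

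\subsection{Tail contribution}
Work on a component of $\K_{0,1+n}(X,\beta)$ where $\star$ has order $r$. Put
\[
P_j=R\pi_*f^*E(Z-j\Sigma_\star).
\]
Let $N$ be a formal line bundle with $c_1(N)=(z-\psi_\star)/r$, where $z$ is a free variable. Define
\[
B=\sum_{j=1}^rP_j\otimes N^j,\qquad\Theta(z)=e_\kappa(P_1+B-B\otimes N^\vee).
\]

\begin{lemma}\label{lem:tail}
We have
\[
\Theta(z)=e_{\kappa+z}(\cV)\,ev_\star^*\mathrm{inv}^*\Upsilon(\kappa,z),\qquad\Theta(\psi_\star)=e_\kappa(P_1).
\]
\end{lemma}

\begin{proof}
The second formula holds because $c_1(N)=0$ at $z=\psi_\star$. For any $\nu\ge1$,
\begin{equation}\label{eq:tele}
P_1+(1-N^\vee)\sum_{j=1}^\nu P_jN^j=P_\nu N^\nu+\sum_{j=1}^{\nu-1}(P_j-P_{j+1})N^j.
\end{equation}
Since $Z$ misses $\Sigma_\star$, formula \eqref{eq:mark} gives
\begin{equation}\label{eq:step}
e_\kappa\big((P_j-P_{j+1})N^j\big)=e_{\kappa+jz/r}(ev_\star^*E_{\langle j/r\rangle}).
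\end{equation}
Take $\nu=r$. Since $\mathrm{inv}^*E_a=E_{1-a}$ for $0<a<1$, the product of the classes \eqref{eq:step} is $ev_\star^*\mathrm{inv}^*\Upsilon$. By Lemma \ref{lem:Z} we have $P_r=\cV\otimes\mathbb L_\star$, so $e_\kappa(P_rN^r)=e_{\kappa+z}(\cV)$.
\end{proof}

In particular, $\Theta$ is a polynomial in $z$ and $\kappa$. Dividing it by $z-\psi_\star$ with remainder in \eqref{eq:I}, we obtain $\mu=\Upsilon\bt+\sum_{\ell\ge1}\mu_\ell$, where
\begin{equation}\label{eq:mul}
\mu_\ell=\sum_{|(\beta,n)|=\ell}\frac{q^\beta}{n!}\tev\Big(\frac{\Theta(z)-\Theta(\psi_\star)}{z-\psi_\star}\,\bt^{\boxtimes n}\cap[\K_{0,1+n}(X,\beta)]^\vir\Big).
\end{equation}
The remainder gives
\begin{equation}\label{eq:neg}
[I]_-=\sum_{\beta,n}\frac{q^\beta}{n!}\tev\Big(\frac{e_\kappa(P_1)\,\bt^{\boxtimes n}}{z-\psi_\star}\cap[\K_{0,1+n}(X,\beta)]^\vir\Big).
\end{equation}

\subsection{Recursive relation}
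\begin{proposition}\label{prop:rec}
Let $(g,m)\ne(0,0)$. Let $\gamma$ be a product of Hodge classes and of descendant insertions at the heavy markings. Then
\begin{multline*}
\sum_{\beta,n}\frac{q^\beta}{n!}\int_{[\K_{g,m+n}(X,\beta)]^\vir}\gamma\,\bt^{\boxtimes n}\,e_\kappa\big(R\pi_*f^*E(Z)\big)\\
=\sum_{\beta,n}\frac{q^\beta}{n!}\int_{[\K_{g,m+n}(X,\beta)]^\vir}\gamma\,\mu^{\boxtimes n}\,e_\kappa(R\pi_*f^*E).
\end{multline*}
\end{proposition}

\begin{proof}
Let $Z_\ell$ be the part of $Z$ formed by the markings and by the tails of size at most $\ell$. Let $A_\ell(\gamma)$ be the left side with $Z_\ell$ in place of $Z$. We claim that, for $\ell\ge1$ and any number of heavy markings,
\begin{equation}\label{eq:rec}
A_\ell(\gamma)=\sum_{k\ge0}\frac1{k!}A_{\ell-1}\Big(\gamma\prod_{j=m+1}^{m+k}ev_j^*\mu_\ell(-\psi_j)\Big).
\end{equation}
On the right, the $k$ new markings are \emph{heavy}.

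Let $\mathfrak B$ be the stack of twisted curves equipped with a vector bundle and with a nonnegative integer degree on each component, subject to the usual stability condition. It is smooth over $\mathfrak M$, since the labelling by degrees is \'etale \cite{Cos} and vector bundles on curves are unobstructed. The stack $\K$ maps to $\mathfrak B$, and the complexes below are pulled back from $\mathfrak B$ and its boundary strata.

By stability, a proper subtail of a tail has smaller size. So the tails of size $\ell$ are pairwise disjoint. Let $\iota:\mathfrak D\to\mathfrak B$ parametrize curves with one distinguished tail of size $\ell$. By (F1), it is the normalization of a normal crossing divisor. Let $N$ be its normal bundle. Then $c_1(N)=(z-\psi_\star)/r$, where $\star$ is the node on the tail and $-z$ is the cotangent class on the other branch.

The universal tail over $\mathfrak D$ embeds in the universal curve as a divisor $\cT$, and $Z_\ell=Z_{\ell-1}+r\cT$. The local equation $uv=\xi$ gives $\cO(\cT)|_\cT=N(-\Sigma_\star)$. The restriction of $Z_{\ell-1}$ to $\cT$ is the whole divisor $Z$ of the tail, regarded as a curve with heavy marking $\star$. Put $V=f^*E(Z_{\ell-1})$. Filtering $V(r\cT)$ by the subsheaves $V(j\cT)$ gives
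\begin{equation}\label{eq:filt}
R\pi_*f^*E(Z_\ell)=R\pi_*V+\iota_*B.
\end{equation}

Let $\iota_k:\mathfrak D_k\to\mathfrak B$ parametrize $k$ ordered distinct tails of size $\ell$. Let $C'$ be the rest of the curve, with the $k$ nodes as additional heavy markings. A tail of size less than $\ell$ either lies in a distinguished tail or is disjoint from all of them. So $Z_{\ell-1}$ restricts to the divisor $Z_{\ell-1}$ of $C'$. The restriction sequence for $C'$ gives
\[
\iota_k^*R\pi_*V=R\pi_*(V|_{C'})+\sum_{j=1}^kP_1^{(j)},
\]
where $P_1^{(j)}$ is the complex $P_1$ of the $j$th tail.

Now apply Lemma \ref{lem:rr} to \eqref{eq:filt}. It shows that $e_\kappa(R\pi_*f^*E(Z_\ell))\cap[\K]^\vir$ equals
\begin{equation}\label{eq:cycle}
\sum_k\frac1{k!}\iota_{k*}\Big(e_\kappa\big(R\pi_*(V|_{C'})\big)\prod_{j=1}^k\Big(r\,\frac{\Theta(z)-\Theta(\psi_\star)}{z-\psi_\star}\Big)^{(j)}\cap\iota_k^![\K]^\vir\Big).
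\end{equation}
The formal division by $c_1(N)$ in that lemma can be carried out while $z$ is a free variable. There $z-\psi_\star$ is not a zero divisor, so it agrees with the polynomial division in \eqref{eq:cycle}. Afterwards we substitute $z=-\psi_{m+j}$ in the $j$th factor.

Multiply \eqref{eq:cycle} by $\gamma\,\bt^{\boxtimes n}$, split the virtual class by (F2), and push forward to the moduli of $C'$. Sum over the distributions of the degree and of the light markings. By \eqref{eq:mul}, the $j$th tail contributes $ev_{m+j}^*\mu_\ell(-\psi_{m+j})$; the factor $r$ is the one in the definition of $\tev$. This proves \eqref{eq:rec}.

For fixed $(\beta,n)$ we have $Z_\ell=Z$ when $\ell$ is large. By \eqref{eq:mark},
\[
e_\kappa(R\pi_*f^*E(Z_0))=e_\kappa(R\pi_*f^*E)\prod_{j\ \mathrm{light}}ev_j^*\Upsilon(\kappa,-\psi_j).
\]
So $A_0$ is the ordinary twisted series with input $\Upsilon\bt$. Iterating \eqref{eq:rec} adds $\sum_\ell\mu_\ell$ to this input.
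\end{proof}

\begin{remark}\label{rem:eq}
The proof consists of the identity of cycles \eqref{eq:cycle} and of push-forwards along $\iota_k$ and along the projection to the moduli of $C'$. Apart from taking degrees, it needs only the properness of $ev_\star$, and not that of $X$. If a torus acts on $X$ and $E$, all these steps are equivariant.
\end{remark}

\subsection{The twisted Lagrangian cone}
\begin{proposition}\label{prop:cone}
We have $J^{tw}(\mu,z)=I(\bt;\kappa,z)$. Conversely, every $F$ as in Corollary \ref{cor:ccit} equals $I(\bt;\kappa,z)$ for some input $\bt$ with coefficients polynomial in $\kappa$.
\end{proposition}

\begin{proof}
We have $P_0-P_1=ev_\star^*E_0$. Apply Proposition \ref{prop:rec} with $(g,m)=(0,1)$ and $\gamma=ev_\star^*(\phi/e_\kappa(E_0))/(z-\psi_\star)$, for all $\phi\in H^*(\bar IX)$. By \eqref{eq:neg}, this gives $[I]_-=[J^{tw}(\mu,z)]_-$. The nonnegative parts agree by definition.

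For the converse, write $I(\bt;\kappa,z)=\Upsilon G_\bt$. Order the monomials $q^\beta t^k$ by the size $|(\beta,\sum_j k_j)|$. A coefficient of $G_\bt-z-\bt$ depends only on coefficients of $\bt$ of smaller size. We can therefore solve $[G_\bt]_+=[G]_+$ recursively, with $\bt$ polynomial in $\kappa$.

Suppose that $G\ne G_\bt$, and let $D$ be a nonzero coefficient of $G-G_\bt$ of least size. It involves only negative powers of $z$. Both $F$ and $I$ are twisted $J$-functions, and their inputs agree in smaller sizes. Hence $\Upsilon D$ has no negative powers of $z$. But $\Upsilon(\kappa,0)$ is monic in $\kappa$ on each component of $\bar IX$, so it is not a zero divisor. Thus $\Upsilon D$ and $D$ have the same lowest power of $z$, a contradiction.
\end{proof}

We now recall the setting of \cite{W2}. There $E=\bigoplus_jL_j$, with $\beta(L_j)\ge0$ for all effective $\beta$, and each variable $t_h$ has weights $w_{hj}\in\mathbb Q_{\ge0}$. For a monomial $q^\beta t^k$ put $\delta_j=\beta(L_j)+\sum_hw_{hj}k_h$. An input is \emph{admissible} if each of its coefficients is supported where every $L_j$ has age $\langle-\delta_j\rangle$. The same then holds for its $J$-function $J^X$. Let $F^{hyp}(\kappa,z)$ be obtained by multiplying each coefficient of $J^X$ by
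\begin{equation}\label{eq:hyp}
\prod_j\ \prod_{0<b\le\delta_j,\ \langle b\rangle=\langle\delta_j\rangle}\big(\kappa+c_1(L_j)+bz\big).
\end{equation}
Wang's theorem states that $i^*F^{hyp}(0,-z)\in\mathcal L_Y$.

\begin{lemma}\label{lem:wang}
The series $F^{hyp}$ satisfies the hypotheses of Corollary \ref{cor:ccit}.
\end{lemma}

\begin{proof}
If $L_j$ has age $a=\langle-\delta_j\rangle\ne0$, then \eqref{eq:hyp} contains the factor with $b=1-a$. This gives the divisibility by $\Upsilon$.

That $F^{hyp}(\kappa,-z)$ lies on $\mathcal L_X^{tw}$ is noted in \cite[\S1.2]{W2}, following \cite{CCIT}. It can also be seen by repeating the proof of Proposition \ref{prop:rec} with other multiplicities. Expand the input in monomials, so that every light marking and every tail carries numbers $\delta_j$. Twist $L_j$ with multiplicity $\nu_j=r\delta_j$ along each light marking and each tail, where $r$ is the order of the marking or of the attaching node. By admissibility and \eqref{eq:mark}, the twist at a marking is integral, removes the age of $L_j$, and contributes \eqref{eq:hyp}.

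Just before we twist along a tail, the twisted $L_j$ is trivial on its proper subtails, by induction. It has age zero at the light markings and degree $\delta_j$ on the tail. So $\nu_j$ is an integer, the bundle is $\cO(\nu_j\Sigma_\star)$ on the tail, and it becomes trivial after the twist. Hence $P_{\nu_j+1}=0$ for this line bundle. By \eqref{eq:tele} and \eqref{eq:step}, $\Theta(z)$ is now the product \eqref{eq:hyp}. The first paragraph of the proof of Proposition \ref{prop:cone} then gives $F^{hyp}=J^{tw}([F^{hyp}-z]_+,z)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The deformation to the normal cone}
Let $\mathbb P(E\oplus\cO)$ be the bundle of lines in $E\oplus\cO$, and put
\[
W=\{(x,\mathfrak l,y)\in\mathbb P(E\oplus\cO)\times\A^1:(s(x),y)\in\mathfrak l\}.
\]
This is the blow-up of $X\times\A^1$ along $Y\times0$. It is smooth, and it is proper over $\A^1$. Hence $\K_{g,n}(W,\beta)$ is proper over $\A^1$, and its evaluation maps are proper.

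Let $\chi$ be the standard character of $\C^*$, and $\lambda=c_1(\chi)$. Let $\C^*$ act on $\A^1$ by $\chi$, and on $E\oplus\cO$ as on $E\chi^{-1}\oplus\cO$. This action preserves $W$. Define
\[
Q=(E\chi^{-1}\oplus\cO)/\cO(-1),
\]
and let $\sigma$ be the invariant section of $Q$ induced by $(0,-1)$. These data have the following properties.
\begin{itemize}
\item[(W1)] The bundle $Q$ is semi-positive, being a quotient of the pullback of $E\oplus\cO$.
\item[(W2)] Over $y\ne0$ we have $W=X\times(\A^1\smallsetminus0)$, $Q\cong E$ and $\sigma=s/y$.
\item[(W3)] The zero locus of $\sigma$ is $Y\times\A^1$. Along it, $(d\sigma,dy):T_W\to Q\oplus\chi$ is surjective, with kernel $T_Y$. The substack $Y_0=Y\times0$ is open and closed in the fixed locus of $W$. Its normal bundle is $Q\oplus\chi$, and $Q|_{Y_0}=E\chi^{-1}$.
\end{itemize}
To see (W3), note that $\sigma$ vanishes exactly where $\mathfrak l=0\oplus\cO$. In the chart where $\mathfrak l$ is spanned by $(v,1)$, the stack $W$ is given by $s(x)=yv$, and $\sigma=v$.

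\subsection{Auxiliary cycle}\label{sec:aux}
Give the stacks of stable maps the derived structure of (F3). Define $\cN=\cN_{g,m|n}(\beta)$ to be the derived zero locus in $\K_{g,m+n}(X,\beta)$ of the section $f^*s\cdot1_Z$ of the complex $R\pi_*f^*E(Z)$. Its closed points are the maps that send the core into $Y$. As $Z$ misses the heavy markings, these evaluate to $\bar IY$.

For an effective degree $\tilde\beta$ on $W$, let
\[
\cM\subset\K_{g,m+n}(W,\tilde\beta)\times\A^1
\]
be the derived zero locus of the section
\[
(f^*\sigma\cdot1_Z,\ f^*y-c)\quad\text{of}\quad R\pi_*f^*Q(Z)\oplus R\pi_*\cO\otimes\chi.
\]
Here $c$ is the coordinate on the last factor. The stack $\cM$ is $\C^*$-equivariant and proper over $\A^1$. Let $\cM_c$ denote its derived fibre over $c$.

Let $\epsilon:X\to W$ be the inclusion of the fibre $y=1$. The map $\epsilon_*$ on $H_2$ is injective, because the projection $W\to X$ is a retraction. Derived mapping stacks commute with fibre products in the target. So by (W2), $\cM_1=\cN_{g,m|n}(\beta)$ if $\tilde\beta=\epsilon_*\beta$, and $\cM_1$ is empty for all other $\tilde\beta$.

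\begin{lemma}\label{lem:qs}
The morphism $\cM\to\mathfrak M\times\A^1$ is quasi-smooth. In particular, $\cM_0$ and $\cN$ have virtual classes.
\end{lemma}

\begin{proof}
At a point $f:C\to W$, the relative tangent complex is
\[
R\Gamma\big(C,[\,f^*T_W\xrightarrow{(1_Z\,d\sigma,\ dy)}f^*Q(Z)\oplus\cO\,]\big),
\]
where the two terms are in degrees $0$ and $1$. We must show that its $H^2$ vanishes. By Serre duality, the dual of $H^2$ consists of the pairs
\[
(p,\eta)\in H^0(f^*Q^\vee\otimes\omega(-Z))\oplus H^0(\omega)\quad\text{with}\quad1_Z\,p\circ d\sigma+\eta\,dy=0.
\]
The core maps to $Y\times\A^1$, and $1_Z$ is generically nonzero on it. By (W3), $p$ and $\eta$ vanish on the core. Then $p=0$ by (W1) and Lemma \ref{lem:van}. Also $\eta=0$, since every section of $\omega$ vanishes on the tails.
\end{proof}

The heavy markings of $\cM$ evaluate to $\bar IY\times\A^1$, so $\gamma$ defines an equivariant class on $\cM$. We pull $\bt$ back along $\bar IW\to\bar IX$. The auxiliary series is
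\begin{equation}\label{eq:aux}
\mathcal A(\lambda)=\sum_{\tilde\beta,n}\frac{q^{\tilde\beta}}{n!}\int_{[\cM_0]^\vir}\gamma\,\bt^{\boxtimes n}.
\end{equation}
Its coefficients are polynomials in $\lambda$, as $\cM_0$ is proper. By (F3), $[\cM_0]^\vir$ and $[\cM_1]^\vir$ are Gysin pullbacks of $[\cM]^\vir$. So non-equivariant integrals over them agree. Identifying $q^\beta$ with $q^{\epsilon_*\beta}$, we obtain
\begin{equation}\label{eq:def}
\mathcal A(0)=\sum_{\beta,n}\frac{q^\beta}{n!}\int_{[\cN_{g,m|n}(\beta)]^\vir}\gamma\,\bt^{\boxtimes n}.
\end{equation}

\subsection{Localization analysis}
In this subsection the core is always taken with respect to the first $m$ markings. Let $\mathcal F\subset\K_{g,m+n}(W,\tilde\beta)^{\fix}$ be the locus of fixed maps that send the core into $Y_0$. As a set, it is the fixed locus of $\cM_0$. Let $\mathcal F_Y\subset\mathcal F$ be the locus where the whole curve maps into $Y_0$.

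Both loci are open and closed in the fixed locus of $\K$. They are closed because they are zero loci. For openness, let $f:C\to W$ be in $\mathcal F$, and recall that a finite cover of $\C^*$ acts on $C$. Let $C_0$ be the maximal connected subcurve which contains the core and maps into $Y_0$. The rest of $C$ consists of tails, attached to $C_0$ by components with nontrivial action. The smoothing parameters of the attaching nodes have nonzero weight, so these nodes persist in every fixed deformation. The action on the deformed $C_0$ remains trivial. Hence it maps to the fixed locus of $W$, and therefore to $Y_0$.

Put
\[
R_Z=R\pi_*f^*Q(Z),\qquad R=R\pi_*f^*Q.
\]

\begin{lemma}\label{lem:fix}
On $\mathcal F$, the weight zero parts $R_Z^{\fix}$ and $R^{\fix}$ are vector bundles. On $\mathcal F\smallsetminus\mathcal F_Y$ we have $e(R^{\fix})=0$.
\end{lemma}

\begin{proof}
For the first claim, we show that the two groups $H^1$ have no invariants. By Lemma \ref{lem:van}, the dual of $H^1(f^*Q(Z))$ embeds in the space of sections of $f^*Q^\vee\otimes\omega(-Z)$ on the core. By (W3), $\C^*$ acts on this space by a nontrivial character.

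An invariant element of $H^1(f^*Q)^\vee$ is an invariant section $(p,\eta)$ of
\[
f^*Q^\vee\otimes\omega\subset(f^*E^\vee\chi\oplus\cO)\otimes\omega.
\]
We show that $p=0$, moving outward from the core. On a component with trivial action, $p$ vanishes because of its weight. This includes the components of the core. Any other component lies in a tail and has at most two special points, so $\omega$ has degree at most zero on it. By induction, $p$ vanishes at its node towards the core. By semi-positivity, $p$ vanishes on the whole component.

The form $\eta$ vanishes on the tails. It also vanishes on the core, because $-\eta$ is the pairing of $(p,\eta)$ with $f^*\sigma$. This proves the first claim.

The invariant section $f^*\sigma$ defines a section of $R^{\fix}$. A map in $\mathcal F$ lands in the fibre $y=0$. By (W3), this section therefore vanishes only on $\mathcal F_Y$.
\end{proof}

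For an equivariant class $\alpha$, write
\[
\int^{\mathcal F}\alpha=\int_{[\mathcal F]^\vir}\frac{\alpha}{e(N^\vir)}
\]
for the contribution of $\mathcal F$ to the localization formula for $\K_{g,m+n}(W,\tilde\beta)$. Put $h=e(R\pi_*\cO\otimes\chi)$. This is a series in Hodge classes and $\lambda^{\pm1}$. On $\mathcal F$ the complex $R\pi_*\cO\otimes\chi$ has no weight zero part, since the core carries all the genus.

By Lemma \ref{lem:fix}, the classes $e_\kappa(R_Z)$ and $e_\kappa(R)$ on $\mathcal F$ are expansions of rational functions of $\kappa$ which are regular at $\kappa=0$. Their values at $\kappa=0$ are $e(R_Z^{\fix})e(R_Z^{\mov})$ and $e(R^{\fix})e(R^{\mov})$.

Let $\mu^W(\kappa,\lambda)$ be the equivariant series $\mu$ of \S\ref{sec:rec} for $(W,Q,\bt)$. By \eqref{eq:mul} and the properness of $ev_\star$, its coefficients lie in $H^*_{\C^*}(\bar IW)[\kappa,z]$. In particular, $\lambda$ need not be inverted.

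\begin{proposition}\label{prop:loc}
We have $\mathcal A(\lambda)=\dl\gamma\dr^Y_{g,m}\big(\mu^W(0,\lambda)|_{\bar IY_0}\big)$.
\end{proposition}

\begin{proof}
Passing to fixed loci commutes with derived fibre products. So the fixed locus of $\cM_0$ is the derived zero locus in $\mathcal F$ of a section of $R_Z^{\fix}$. By Lemma \ref{lem:fix} and (F3), its virtual class pushes forward to $e(R_Z^{\fix})\cap[\mathcal F]^\vir$. Its virtual normal bundle is $N^\vir-R_Z^{\mov}-R\pi_*\cO\otimes\chi$. Thus (F4) gives
\begin{equation}\label{eq:loc1}
\mathcal A(\lambda)=\sum_{\tilde\beta,n}\frac{q^{\tilde\beta}}{n!}\int^{\mathcal F}\gamma\,h\,\bt^{\boxtimes n}\,e_\kappa(R_Z)\Big|_{\kappa=0}.
\end{equation}

We claim that Proposition \ref{prop:rec} holds for $(W,Q)$, with $\int^{\mathcal F}$ in place of the integral. By (F4), a localized equivariant homology class is uniquely a sum of classes on the components of the fixed locus. The operation $\int^{\mathcal F}$ takes the degree of the part for which the core maps to $Y_0$. The maps in Remark \ref{rem:eq} are proper and equivariant. They only glue or remove tails, so they do not change the core. Hence they commute with this operation, which proves the claim. The classes $\gamma_j$ are allowed as insertions, because they extend from $\bar IY_0$ to localized equivariant classes on $\bar IW$.

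The resulting identity of series in $\kappa^{-1}$ is an identity of rational functions, so we may set $\kappa=0$. Formula \eqref{eq:loc1} becomes
\[
\mathcal A(\lambda)=\sum_{\tilde\beta,n}\frac{q^{\tilde\beta}}{n!}\int^{\mathcal F}\gamma\,h\,\mu^W(0,\lambda)^{\boxtimes n}\,e(R^{\fix})e(R^{\mov}).
\]
By Lemma \ref{lem:fix}, only $\mathcal F_Y$ contributes. This is the moduli of stable maps to $Y_0$, with its usual virtual class. On it we have $R^{\fix}=0$ and $N^\vir=R+R\pi_*\cO\otimes\chi$, by (W3). So $h\,e(R^{\mov})$ cancels $e(N^\vir)$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:allg}]
Set $\lambda=0$ in Proposition \ref{prop:loc}. The inclusions of $Y\times0$ and $Y\times1$ in $W$ both factor through $Y\times\A^1$. So they induce the same maps on curve classes and on the non-equivariant cohomology of inertia stacks. Thus $\mu^W(0,0)|_{\bar IY_0}=i^*\epsilon^*\mu^W(0,0)$.

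By (W2), over $y\ne0$ the moduli of genus zero maps to $W$ is the product of the moduli for $X$ with $\A^1\smallsetminus0$. It carries the product virtual class, and $Q$ is the pullback of $E$. Proper push-forward commutes with restriction to an open set. Hence $\epsilon^*\mu^W(0,0)=\mu(\bt;0,z)$. We conclude that $\mathcal A(0)=\dl\gamma\dr^Y_{g,m}(\tau)$, and \eqref{eq:def} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In each case we compute $[\cN]^\vir$ and apply Theorem \ref{thm:allg}. The section $s$ induces a section of $E_0$ on $\bar IX$. It cuts out $\bar IY$ transversally, as one sees by taking invariants in the surjection $ds:T_X|_Y\to E|_Y$.

(1) Take $(g,m)=(0,1)$. By Lemma \ref{lem:Z} and Serre duality, the fibrewise $H^1$ of $P_j$ is dual to $H^0(f^*E^\vee((j-r-1)\Sigma_\star))$. For $j\le r$ this vanishes, by Lemma \ref{lem:van}. So
\[
0\to P_1\to P_0\to ev_\star^*E_0\to0
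\]
is an exact sequence of vector bundles. The section of $P_0$ defining $\cN$ maps to $ev_\star^*s$. By (F3), $[\cN]^\vir$ pushes forward to $e(P_1)\cap i^![\K]^\vir$ on $ev_\star^{-1}(\bar IY)$. Gysin pullback commutes with proper push-forward, so \eqref{eq:neg} gives
\[
\sum_{\beta,n}\frac{q^\beta}{n!}\tev\Big(\frac{\bt^{\boxtimes n}}{z-\psi_\star}\cap[\cN_{0,1|n}(\beta)]^\vir\Big)=i^*[I(\bt;0,z)]_-.
\]
By Theorem \ref{thm:allg} and Poincar\'e duality on $\bar IY$, the left side is $[J^Y(\tau,z)]_-$. The nonnegative parts agree by the definition of $\tau$.

(2) Take $(g,m)=(0,2)$, so that $\cO(Z)=\omega(\Sigma_1+\Sigma_2)$. Since $H^0(f^*E^\vee(-\Sigma_1))=0$, we have an exact sequence of vector bundles
\[
0\to\pi_*(f^*E\otimes\omega(\Sigma_1))\to\pi_*f^*E(Z)\to ev_2^*E_0\to0,
\]
and the higher direct images vanish. As in (1), $[\cN]^\vir$ pushes forward to the Euler class of the first term capped with $i^![\K]^\vir$, on $ev_2^{-1}(\bar IY)$. The projection formula gives the claim.

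(3) Take $(g,m)=(1,0)$. By Lemma \ref{lem:Z}, Serre duality and the hypothesis, $R\pi_*f^*E(Z)$ is the vector bundle $\pi_*(f^*E\otimes\omega)\otimes\mathbb H^\vee$. By (F3), $[\cN]^\vir$ pushes forward to its Euler class capped with $[\K]^\vir$.

Finally, let $E$ be ample and $\beta\ne0$. A section of $f^*E^\vee$ vanishes on every non-contracted component. As $E$ is nef, it also vanishes on every component where it has a zero. So it vanishes everywhere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ccit}]
By Proposition \ref{prop:cone}, $F=I(\bt;\kappa,z)$ with $\bt$ polynomial in $\kappa$. Set $\kappa=0$, and apply Theorem \ref{thm:main}(1) to the input $\bt|_{\kappa=0}$.
\end{proof}

\subsection{Examples}\label{sec:ex}

\begin{example}[The quintic]
Let $X=\mathbb P^4$, $E=\cO(5)$ and $\bt=0$, and let $H$ be the hyperplane class. In degree one, $\cV$ has Chern roots $5H+k\psi$ for $0\le k\le4$, and $ev_*(z-\psi)^{-1}=z/(H+z)^5$. This gives $\mu=(96z+650H)q+O(q^2)$.

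We have $\K_{1,0}(\mathbb P^4,1)=\overline M_{1,1}\times\K_{0,1}(\mathbb P^4,1)$. Its obstruction bundle is $\mathbb H^\vee\otimes U$, where $U$ has rank three and $c(U)=(1+H)^5/(1-\psi)$. The right side of Theorem \ref{thm:main}(3) is
\[
\int e(\mathbb H^\vee\otimes U)\cdot5H\prod_{k=1}^4\big(5H+k\psi-c_1(\mathbb H)\big)=-\frac{7550}{24}.
\]
Since $\int_Yc_3(Y)=-200$ and $\int_Yc_2(Y)H=50$, the left side is $N_{1,1}+(96\cdot200-650\cdot50)/24$. We recover the known genus one, degree one invariant $N_{1,1}=2875/12$.
\end{example}

The next two examples use the following fact. For a projective surface with a holomorphic symplectic form, all virtual classes of nonzero degree vanish \cite{KiL}.

\begin{example}[Semi-positivity is needed]
Let $Y$ be a smooth rational curve in a K3 surface $X$, and $E=\cO(Y)$. Then $\Upsilon=1$ and $J^{tw}(0,z)=z$. The series \eqref{eq:I} at $\bt=0$, with $\cV$ read as a complex, also equals $z$. But $J^Y(0,z)\ne z$, since $Y=\mathbb P^1$. So Theorem \ref{thm:main}(1) and Corollary \ref{cor:ccit} fail for this $E$, although the limit $\kappa\to0$ exists before restriction to $Y$.
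\end{example}

\begin{example}[The range of genera is optimal]
For any $g\ge1$, let $Y$ be a smooth curve of genus $g$ in an abelian surface $X$, and $E=\cO(Y)$. Then $E$ is nef, and it is ample if $g\ge2$. For $\bt=0$ we have $\tau=0$. The unmarked genus $g$ invariant of $Y$ in degree $[Y]$ equals $1$, as it counts the identity map. Every integral over a virtual class of $X$ of nonzero degree vanishes.

Thus the hypothesis of Theorem \ref{thm:main}(3) cannot be replaced by nefness. For $g\ge2$, no formula of that kind holds for all ample line bundles.
\end{example}

\begin{example}[Divisibility is needed]\label{ex:div}
This example is in the spirit of \cite{CGIJJM}. Let $\boldsymbol\mu_3$ act faithfully on a curve $C$, with a fixed point $p$ and with quotient of positive genus. Let $X=[C\times C/\boldsymbol\mu_3]$, with the inverse action on the second factor. Put $Y=[C\times\{p\}/\boldsymbol\mu_3]$ and $E=\cO(Y)$. The bundle $E$ is nef, and all genus zero maps to $X$ have degree zero.

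Let $\mathbf 1_\zeta$ be the unit class of the sector at $(p,p)$ which has age $1/3$ in $Y$. All twisted sectors of $X$ have age one. So genus zero moduli with only twisted markings have virtual dimension $-1$. Their virtual classes vanish, and so do their pullbacks under forgetting an untwisted marking. Hence $J^{tw}(t\mathbf 1_\zeta,z)=z+t\mathbf 1_\zeta$, which is polynomial in $\kappa$. On $Y$, however, the Chen--Ruan square of $\mathbf 1_\zeta$ is nonzero. So $J^Y(t\mathbf 1_\zeta,z)\ne z+t\mathbf 1_\zeta$.
\end{example}

\appendix
\section{Boundary contribution}
We prove the form of the Riemann--Roch theorem used in Proposition \ref{prop:rec}. For a smooth divisor it is Riemann--Roch without denominators \cite[\S15.3]{Fu}. Chern classes of perfect complexes are understood as rational operational classes.

Let $\mathfrak B$ be a smooth algebraic stack. Let $\iota:\mathfrak D\to\mathfrak B$ be the normalization of a normal crossing divisor, with normal bundle $N$, and put $x=c_1(N)$. Let $\iota_k:\mathfrak D_k\to\mathfrak B$ parametrize $k$ ordered distinct branches. For a perfect complex $B$ on $\mathfrak D$, put
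\[
b=\frac{e_\kappa(B-B\otimes N^\vee)-1}{x}.
\]
The numerator is a universal series in $\kappa^{-1}$, $x$ and $\mathrm{ch}(B)$ which vanishes at $x=0$, and the division is formal. Let $b^{(j)}$ be the pullback of $b$ along the $j$th projection $\mathfrak D_k\to\mathfrak D$.

\begin{lemma}\label{lem:rr}
Let $K$ be a separated Deligne--Mumford stack of finite type with a morphism to $\mathfrak B$, and let $\alpha\in A_*(K)$. Then
\[
e_\kappa(\iota_*B)\cap\alpha=\sum_{k\ge0}\frac1{k!}\iota_{k*}\big(b^{(1)}\cdots b^{(k)}\cap\iota_k^!\alpha\big).
\]
The same holds equivariantly for a torus acting on $K$ over $\mathfrak B$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:grr}
\mathrm{ch}(\iota_*B)\cap\alpha=\iota_*\Big(\mathrm{ch}(B)\,\frac{1-\exp(-x)}{x}\cap\iota^!\alpha\Big).
\end{equation}
Both sides commute with proper push-forward. So we may assume that $K$ is a smooth quasi-projective variety and $\alpha=[K]$.

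\'Etale locally, $K\times_{\mathfrak B}\mathfrak D$ is a disjoint union of zero loci of single functions on $K$. Each function is either zero or not a zero divisor. Accordingly $K\times_{\mathfrak B}\mathfrak D=D'\sqcup D''$, where $D'\to K$ is finite \'etale and $D''\to K$ is a finite local complete intersection morphism of codimension one. We have $\iota^![K]=x\cap[D']+[D'']$.

Along $D''$ the base change is Tor-independent, and \eqref{eq:grr} is Grothendieck--Riemann--Roch \cite[Corollary 18.3.1]{Fu}. Along $D'$, the Koszul resolution shows that the contribution to the pullback of $\iota_*B$ is the push-forward of $B-B\otimes N^\vee$. This again agrees with \eqref{eq:grr}.

For a complex $V$ of rank zero,
\[
\log e_\kappa(V)=\sum_{l\ge1}(-1)^{l-1}(l-1)!\,\mathrm{ch}_l(V)\kappa^{-l}.
\]
So \eqref{eq:grr} gives $\log e_\kappa(\iota_*B)=\iota_*u$, where $u=x^{-1}\log e_\kappa(B-B\otimes N^\vee)$.

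The $p$-fold fibre product of $\mathfrak D$ over $\mathfrak B$ is a disjoint union of copies of the stacks $\mathfrak D_k$, one for each partition of $\{1,\dots,p\}$ into $k$ blocks. By the excess intersection formula, a block of size $d$ contributes the factor $u^dx^{d-1}$ to $(\iota_*u)^p$. Summing with the weights $1/p!$ gives
\[
\exp(\iota_*u)=\sum_k\frac1{k!}\iota_{k*}\prod_{j=1}^k\Big(\frac{\exp(xu)-1}{x}\Big)^{(j)}.
\]
This is the stated formula. The equivariant case follows by applying it to finite-dimensional approximations of the Borel construction of $K$.
\end{proof}

\end{document}
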